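# Nonresolvable homology manifolds from the Whitney trick

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a direct proof of the theorem of Bryant, Ferry, Mio, and Weinberger that every simply connected closed $n$-manifold, $n\ge 6$, has the homotopy type of a generalized manifold of any prescribed index. The examples are inverse limits of manifolds with cells attached. The construction uses no controlled surgery exact sequence, no stability theorem, and no $UV^1$ maps.

A *generalized $n$-manifold* is a finite-dimensional ANR $X$ whose local homology groups $H_*(X,X-\{x\})$ are everywhere those of $\mathbb R^n$. A *resolution* of $X$ is a proper cell-like map onto $X$ from a topological $n$-manifold. For $n\ge5$, Edwards [E] proved that a resolvable generalized manifold with the disjoint disks property is a manifold. The recognition of manifolds thus leads to the following question.

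**Resolution problem** (see [C]). Is every generalized manifold resolvable?

Quinn [Q2] attached to each connected $X$ an integer $I(X)\equiv1\pmod 8$, which in high dimensions equals $1$ exactly when $X$ is resolvable. Bryant, Ferry, Mio, and Weinberger [BFMW1, BFMW2] then showed that all values occur.

**Theorem 1.** *Let $M_0$ be a simply connected closed topological $n$-manifold, $n\ge6$, and let $\iota\equiv1\pmod 8$. There is a compact generalized $n$-manifold $X$ homotopy equivalent to $M_0$ with $I(X)=\iota$.*

Their proof, also explained in [HR], builds a tower of Poincaré complexes with ever better local duality. Each stage uses the controlled surgery exact sequence, with its realization theorem, the calculation of its obstruction groups, and their stability. Stability was established later, in [PQR, PY, F]. Each stage also uses a deformation theorem of Bestvina and Walsh to make the control map $UV^1$. Mio and Ranicki [MR] made the first controlled stage explicit over a torus, using the product of the torus with the form $E_8$. Quinn [Q3] sketched a homotopy-theoretic variant of the construction, which again depends on stability.

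*Remarks on the proof.* We keep the tower of [BFMW2], and we take the index from a product with a quadratic form, as in [BFMW2, MR]. Three things change.

First, each stage is a manifold $M$ with cells attached to kill a nonsingular system of spheres. Duality is then immediate, and no realization theorem is needed.

Second, the Witt class of this system is given at *every* stage by one formula, $E\otimes C(M)$ plus a constant. This formula has representatives at all scales, and it is invariant under cobordism of $M$. So no controlled $L$-group has to be calculated or shown to be stable.

Third, we restore local simple connectivity after surgery by changing the metric instead of the map: the new handles are declared to be very long.

What remains of surgery theory is the Whitney trick with integer intersection numbers. Our way of handling epsilons is borrowed from controlled algebra; compare the categories of sequences in [BLR].

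### Small objects

Spaces will come in sequences indexed by $j$. We suppress the index, and assertions are meant for all large $j$. Each space maps to a compact pseudometric space $B=B_j$, where sizes are measured. A collection of cells, arcs, or homotopy tracks is *small* if their diameters tend uniformly to $0$ as $j\to\infty$.

A space $Y$ is *locally $1$-connected* if every small collection of maps of $S^0$ or $S^1$ into $Y$ bounds a small collection of disks. General position gives the following.

$(*)$ *If $Z$ is built from $Y$ with small cells of bounded dimension, all of dimension at least $3$, then $Y$ is locally $1$-connected if and only if $Z$ is.*

In particular, surgery preserves local $1$-connectivity if the handles of the trace are small and have index at least $3$ from both ends.

Let $\mathbb A(B)$ be the following additive category. An object is a sequence of finitely generated free abelian groups with bases, each basis element being placed at a point of $B$. A morphism is a sequence of matrices whose nonzero entries join points a small distance apart. Transposition is an involution. All isomorphisms and chain equivalences below are in this category.

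Write $n=2k$ or $2k+1$, so $k\ge3$. A *form* is a nonsingular $(-1)^k$-quadratic form in $\mathbb A(B)$, and $\operatorname{Hyp}(A)$ is the hyperbolic form on $A\oplus A^*$. Every lagrangian $F$ of a form $H$ has a complementary lagrangian, which identifies $H$ with $\operatorname{Hyp}(F)$. A *formation* $(H;F,G)$ is a form with two lagrangians. It is *trivial* if they are complementary.

The construction uses three standard inputs.

**Handles** [KS]. Compact topological manifolds and cobordisms of dimension at least $6$ have handle decompositions with arbitrarily small handles. General position, transversality, and the Whitney trick hold in them. A small decomposition of a closed oriented $M$ gives a symmetric Poincaré complex $C(M)$ in $\mathbb A(B)$, unique up to equivalence. An oriented cobordism over $B$ gives a cobordism of these complexes [R1, Y]. We use small handle decompositions to treat manifolds as finite complexes.

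**Whitehead's theorem.** Let $Y\to Z$ be a map over $B$ between locally $1$-connected finite complexes of bounded dimension with small cells. If it is a chain equivalence in $\mathbb A(B)$, then it is a *small homotopy equivalence*, meaning that it has a homotopy inverse with small homotopies. This is the usual theorem, proved with the eventual Hurewicz theorem of [Q1, §5].

**Witt groups** [R1, R2]. In any additive category with involution, the cobordism group $L_n$ of quadratic Poincaré complexes has the following description.

- Every element of $L_{2k}$ is represented by a form. If $H$ represents $0$, then $H\oplus\operatorname{Hyp}(A)\cong\operatorname{Hyp}(L)$ for some $A$ and $L$.
- Every element of $L_{2k+1}$ is represented by a formation. Trivial formations represent $0$, and $[H;F,G]+[H;G,G']=[H;F,G']$. A formation representing $0$ is stably isomorphic to a boundary.

In a boundary formation the two lagrangians have a common complementary lagrangian. The same holds for the sum of two copies of a trivial formation in $\mathbb A(B)$. Hence *a formation representing $0$ has such a common complement after a trivial formation is added.*

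### Spheres in the middle dimension

Let $\Sigma$ be a closed oriented $2k$-manifold. We say that $H$ is *realized* in $\Sigma$ if each basis element is given a nearby small framed immersed $k$-sphere, and the intersection and self-intersection numbers of these spheres are those of $H$. Let $\Sigma[H]$ be $\Sigma$ with a small $(k+1)$-cell attached along each sphere.

**Lemma 1.** *Suppose that $\Sigma$ is locally $1$-connected and that $H$ is realized in $\Sigma$.*

(a) *For each split injection $\phi:P\to H$, the induced, possibly singular, form on $P$ is realized in $\Sigma$. The sphere for a basis element $a$ bounds a small disk in $\Sigma[H]$ whose relative cellular chain is $\phi(a)$.*

(b) *Suppose that one family of small framed spheres realizes the zero form and has zero intersection numbers with a second. Then a small regular homotopy of the first family makes its members embedded, pairwise disjoint, and disjoint from the second.*

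*Proof.* For (a), tube together suitably oriented parallel copies of the given spheres along small arcs, as prescribed by $\phi(a)$. The intersection numbers are given by the sum formulas of [W, Theorem 5.2]. Copies of the attached cells, joined along the tubes, form the disk.

For (b), pair the points to be removed so that the signs cancel. Each Whitney circle lies on at most two small spheres which meet, so it is small and bounds a small disk. For each $j$ there are finitely many disks. Since $k\ge3$, general position makes them embedded and disjoint, with interiors missing all the spheres. Perform the Whitney moves on the first family. ∎

**Lemma 2.** *In the same situation, suppose $H\cong H_0\oplus\operatorname{Hyp}(L)$. Represent $H_0$ and $L$ as in Lemma 1, with the spheres of $L$ disjointly embedded and missing those of $H_0$. Let $T$ be the trace of surgery on $L$, from $\Sigma$ to $\Sigma_L$. The disks of Lemma 1 extend the identity of $\Sigma$ to a map $T[H_0]\to\Sigma[H]$, and its restriction*
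$$\Sigma_L[H_0]\longrightarrow\Sigma[H]$$
*is a chain equivalence.*

*Proof.* Define the map by retracting $T$ to the union of $\Sigma$ and the cores of the handles, and sending cores and cells to their disks. We take the attaching tubes as thin as we please, and the map factors through the core on each handle.

Represent $L^*$ by spheres too, and let $Z$ be $T[H_0]$ with cells attached along them. The map extends to $Z\to\Sigma[H]$. On chains relative to $\Sigma$ it is the isomorphism $H_0\oplus L\oplus L^*\to H$.

Relative to $\Sigma_L[H_0]$, the space $Z$ consists of the $k$-dimensional cocores of the handles and the $(k+1)$-cells for $L^*$. The boundary operator is the matrix of intersections of $L^*$ with $L$, which is $\pm1$. Thus $\Sigma_L[H_0]\to Z$ is also a chain equivalence. ∎

### Models

Orient $M_0$ and fix an even unimodular symmetric form $E$ over $\mathbb Z$, regarded as a quadratic form. Put $\theta=-E\otimes C(M_0)$, an ordinary quadratic Poincaré complex over $\mathbb Z$. For a closed connected oriented $n$-manifold $M$ over $B$, define
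$$\sigma(M)=[E\otimes C(M)]+[\theta]\in L_n(\mathbb A(B)),$$
where all of $\theta$ is placed at one point of $M$.

Tensoring $\theta$ with a finely subdivided path shows that the point does not matter. For the same reason, $\sigma(M)=\sigma(M')$ whenever $M$ and $M'$ are joined by a connected oriented cobordism over $B$.

**Definition.** A *model* $(M,X,d)$ is a sequence of closed connected oriented $n$-manifolds $M$, spaces $X\supset M$, and continuous pseudometrics $d$ on $X$. Sizes are measured in $B=(X,d)$. We require $M$ to be locally $1$-connected and $X$ to be obtained as follows.

- If $n=2k$, a form $H$ representing $\sigma(M)$ is realized in $M$, and $X=M[H]$.
- If $n=2k+1$, a bicollared hypersurface divides $M$ as $M_-\cup_\Sigma M_+$. A formation $(H;F_-,F_+)$ represents $\sigma(M)$, and $H$ is realized in $\Sigma$. For each basis element $f$ of $F_\pm$ we are given a small $k$-sphere in $\Sigma$. It bounds a small disk in $M_\pm$, and also a small disk in $\Sigma[H]$ with relative chain $f$. Attach a small $(k+2)$-cell to $M_\pm\cup\Sigma[H]$ along each such pair of disks, and call the result $X_\pm$. Then $X=X_-\cup_{\Sigma[H]}X_+$.

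Each $X$ is a compact $n$-dimensional ANR. Its fundamental class is the image of $[M]$.

**Lemma 3.** *For any model, $C(X)$ is a symmetric Poincaré complex in $\mathbb A(B)$, and*
$$C(M)\simeq C(X)\oplus K$$
*as symmetric complexes. Here $K$ is the symmetrized complex of the given form or formation.*

*Proof.* The attaching maps give a chain map $K\to C(M)$ with mapping cone $C(X)$. For even $n$, the complex $K$ is $H$ in degree $k$. For odd $n$, it is $F_-\oplus F_+\to H$ in degrees $k+1$ and $k$. It suffices to show that
$$K\to C(M)\simeq C(M)^{n-*}\to K^{n-*}$$
is an equivalence, for then $K$ splits off orthogonally with complement $C(X)$.

For even $n$ this composite is the intersection matrix of $H$, up to sign, and so is invertible.

For odd $n$, the even case applies to $\Sigma\subset\Sigma[H]$. The complexes associated in the same way to $M_\pm\subset X_\pm$ are $H/F_\pm$ in degree $k$ and, relative to $\Sigma$, $F_\pm$ in degree $k+1$. Duality in $M_\pm$ pairs these by intersecting spheres with disks. Up to sign this is the pairing of $H/F_\pm$ with $F_\pm$ given by the form, which is perfect. So $K$ is the union of the two null-cobordisms of $H$ defined by the lagrangians. This union is Poincaré, and it is the complex of the formation. ∎

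### Refining a model

**Proposition.** *Let $(M,X,d)$ be a model. On each $X$ choose a metric $\rho\ge d$ inducing the topology. For each large $j$ there is a model $(M',X',d')$, whose terms are indexed by a new variable $l$, together with maps $p:X'\to X$ such that:*

1. *$d'(x,y)\ge\rho(px,py)$ for all $x,y\in X'$;*
2. *$p$ preserves fundamental classes and is a homotopy equivalence over $(X,d)$, with homotopies that are small as $j\to\infty$, uniformly in $l$.*

*Proof.* There are now two scales. *Small* refers to $d$, as $j\to\infty$ uniformly in $l$. *Tiny* refers to $\rho$, with $j$ fixed and $l\to\infty$. Everything above applies in either sense.

A tiny object becomes small after finitely many $l$ are discarded for each $j$, and we always discard them. Since each $M$ is a compact manifold, $M$ is locally $1$-connected in the tiny sense as well as the small one.

We first construct the following data, treating the two parities separately.

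- A manifold $M''$ obtained from $M$ by tiny surgeries, and a manifold $M'$ obtained from $M''$ by surgery on disjoint small framed $k$-spheres. We call the handles of these last surgeries *long*. Let $W$ be the trace of all the surgeries.
- A tiny form or formation representing $\sigma(M)$ in $L_n(\mathbb A(M,\rho))$. It is realized in $M'$, away from the long handles, and defines a complex $X'\supset M'$.
- A map $q:W\cup X'\to X$ whose restriction $p$ to $X'$ is a chain equivalence over $(X,d)$. On $M$ it is the inclusion, up to a tiny homotopy. On each long handle it is small and factors through the core. On the other handles and on the new cells it is tiny.

*Even dimensions.* Choose a tiny form $H'$ representing $\sigma(M)$. The diagonal lagrangian gives a tiny isomorphism $H'\oplus-H'\cong\operatorname{Hyp}(H')$. In the small category $H$ and $H'$ both represent $\sigma(M)$, so
$$H\oplus-H'\oplus\operatorname{Hyp}(A)\cong\operatorname{Hyp}(L)$$
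for some $A$ and $L$.

Form $M''$ by adding to $M$ one tiny summand $S^k\times S^k$ near each basis element of $H'\oplus A$, away from the spheres of $H$. Then $M''$ is locally $1$-connected in both senses, and it realizes
$$\widehat H=H\oplus\operatorname{Hyp}(H')\oplus\operatorname{Hyp}(A)\cong H'\oplus\operatorname{Hyp}(L).$$

Use Lemma 1 in the tiny sense to represent the summand $H'\subset\operatorname{Hyp}(H')$. Then use it in the small sense to represent $L$ by disjoint embedded spheres missing those of $H'$. Let $M'$ be the result of surgery on $L$, and put $X'=M'[H']$.

Each added summand, together with its two cells, is a tiny contractible set. Collapsing these sets gives a small equivalence $M''[\widehat H]\to X$. Its composite with the map of Lemma 2 is a chain equivalence
$$p:X'\to M''[\widehat H]\to X.$$
Lemma 2 defines this map on the trace from $M''$ to $M'$ as well. The collapse $M''\to M$ extends over the trace of the connected sums. This gives $q$.

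*Odd dimensions.* We begin by making $\Sigma$ dense. Give $M_+$ a tiny handle decomposition on $\Sigma$, and transfer the handles of index at most $2$ to $M_-$. Then repeat with the two sides exchanged.

The data of the model occupy dimensions at most $k+1$. Since $2+(k+1)<2k+1$ and $1+(k+1)<2k$, a tiny move makes the data miss the transferred handles and their feet. They therefore survive for the new hypersurface. The space $X$ changes only by a small equivalence that is the identity on $M$.

Both sides are now built on $\Sigma$ from tiny handles of index at least $3$. Thus every point of $M$ is a tiny distance from $\Sigma$, and by $(*)$, $\Sigma$ is locally $1$-connected in both senses.

We can now add any trivial formation to the model. For each hyperbolic pair, transfer an unknotted $k$-handle from $M_+$ to $M_-$ inside a tiny ball missing the data. This adds to $\Sigma$ a summand $S^k\times S^k$ whose factors bound tiny disks on opposite sides. It adds to $X$ cancelling pairs of cells, which collapse onto those disks.

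Choose a tiny formation $(H';F',G')$ representing $\sigma(M)$. Choose tiny lagrangians $F''$ and $G''$ complementary to $F'$ and $G'$, and identify $H'$ with $\operatorname{Hyp}(F')=F'\oplus F''$. The addition formula gives $[H';G'',F'']=-\sigma(M)$. Hence
$$(H\oplus H';\,F_-\oplus G'',\,F_+\oplus F'')$$
represents $0$ in the small category. After adding a trivial formation to $(H;F_-,F_+)$, we may assume that these two lagrangians have a common complement $L_3$.

Next add the trivial formation $(H';F',F'')$ to the model. Write $Y=\Sigma[H\oplus H']$, and let $\widehat X=\widehat X_-\cup_Y\widehat X_+$ be the enlarged complex. It has a small equivalence to $X$ that fixes $M$ and is tiny on the added cells.

Let $D\subset H$ be a lagrangian complementary to $F_-$. In the list
$$L_1=D\oplus G',\qquad L_2=F_-\oplus G'',\qquad L_3,\qquad F_+\oplus F'',$$
each lagrangian is complementary to the next. By Lemma 1, represent each $L_i$ by disjoint embedded spheres in $\Sigma$. For $L_1$, first embed $G'$ using tiny spheres and disks, and then embed $D$ in the complement of those spheres.

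Let $T_i$ be the trace of surgery on $L_i$, with far end $\Sigma_i$. Put
$$M'=(M_-\cup_\Sigma T_1)\cup_{\Sigma_1}(T_1\cup_\Sigma T_2)\cup_{\Sigma_2}(T_2\cup_\Sigma T_3)\cup_{\Sigma_3}(T_3\cup_\Sigma M_+).$$
This is the result of surgery on $M$ along $L_1,L_2,L_3$ in three nearby parallel copies of $\Sigma$. The surgeries on $G'$ are tiny and give $M''$. All the others are counted as long.

The hypersurface $\partial M_-\subset M'$ realizes $H'$. The spheres of $F'$ bound tiny disks in $M_-$. Those of $G'$ bound tiny disks on the other side, namely the cores in the first copy of $T_1$. So $(H';F',G')$ is realized in $M'$, and it defines $X'$.

Map $M_\pm$ to $\widehat X$ by inclusion, and map each $T_i$ to $Y$ as in Lemma 2. These maps extend over $W$ by the same disks. Send the new cells for $H'$ and $F'$ to the corresponding cells of $\widehat X$. The two hemispheres bounding a new cell for $G'$ map to the same tiny disk in $Y$, so send the cell into that disk. Composing with $\widehat X\to X$ defines $q$.

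To show that $X'\to\widehat X$ is a chain equivalence, we check the displayed pieces one at a time.

- Each $\Sigma_i\to Y$ is a chain equivalence by Lemma 2.
- For $i=1,2$, the map $T_i\cup_\Sigma T_{i+1}\to Y$ induces, relative to $\Sigma$, the isomorphism $L_i\oplus L_{i+1}\to H\oplus H'$.
- The map $T_3\cup M_+\to\widehat X_+$ induces, relative to $M_+$, the isomorphism $L_3\to(H\oplus H')/(F_+\oplus F'')$.
- The first piece, together with all the new cells, maps to $\widehat X_-$. Relative to $M_-$, its chain complex is
$$F'\oplus G'\to D\oplus G'\oplus H',\qquad (f,g)\mapsto(0,-g,f+g).$$
This is split injective with cokernel $D\oplus H'/F'$. The relative complex of $\widehat X_-$ is split injective with cokernel $H/F_-\oplus H'/F'$. The induced map of cokernels is an isomorphism, by the choice of $D$.

By Mayer–Vietoris, $p$ is a chain equivalence.

*The new metric.* We return to both parities. Measured through $q$ in $(X,d)$, the spaces $X$ and $X'$ are locally $1$-connected by $(*)$. Whitehead's theorem makes $p$ a small homotopy equivalence. The cobordism $W$ shows that $p$ preserves fundamental classes. This proves (2).

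Now fix $j$. Regard the core of each long handle $D^{k+1}\times D^{n-k}$ as a Euclidean disk. Choose its radius at least $1$, and so large that
$$\rho(qx,qy)\le|x-y|+1/l$$
for $x,y$ in that core. This is possible by uniform continuity.

Identify the boundaries of all these disks to one point $o$, and give the resulting wedge of spheres its path metric. Map $W\cup X'$ to the wedge by a map $w$ that projects each long handle to its core and sends everything else to $o$. Define
$$d'(x,y)=\rho(qx,qy)+\operatorname{dist}(wx,wy).$$
Then (1) holds. Off the long handles $d'$ is the pullback of $\rho$, so all the tiny data are small for $d'$ as $l\to\infty$. Two conditions in the definition of a model remain to be checked.

First, *$M'$ is locally $1$-connected for $d'$.* Let $\gamma$ be a map of $S^0$ or $S^1$ into $M'$ of diameter at most $r$, where $1/l\le r<1/3$.

Suppose some point of $w\gamma$ is farther than $2r$ from $o$. Then $\gamma$ lies in $\beta\times S^{n-k-1}$, where $\beta$ is a Euclidean ball of radius $r$ in one core. This set is simply connected and has diameter at most $5r$.

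Otherwise, push $\gamma$ radially out of the cores, along tracks of diameter at most $5r$. It then lies in the complement of the open surgery tubes in $M''$. By $(*)$, $M''$ is locally $1$-connected in the tiny sense, so $\gamma$ bounds a disk in $M''$ whose size tends to $0$ with $r$ and $1/l$. The surgery spheres have codimension $n-k\ge3$, so we can move the disk off them and then radially out of their tubes. The last move has size zero, since $q$ is constant on the normal disks. The disk now lies in $M'$, as required.

Second, *the new form or formation represents $\sigma(M')$.* Work over $(W\cup X',d')$. There it represents $\sigma(M)$, by its choice, and $\sigma(M)=\sigma(M')$ because of $W$. Every point of $W$ is close to $M'$, uniformly as $l\to\infty$, since $d'$ does not see the factor $D^{n-k}$ of a long handle. Hence $\mathbb A(X',d')\to\mathbb A(W\cup X',d')$ is an equivalence of categories with involution, and the equality holds over $X'$. ∎

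### Proof of Theorem 1

Start with the constant sequence $M=X=M_0$, with $d=0$ and $H=0$. For odd $n$, let $\Sigma$ bound a ball. This is a model: local $1$-connectivity for $d=0$ is just simple connectivity, and $\sigma(M_0)=0$ by the choice of $\theta$.

Apply the Proposition, select one term with $j$ large, and repeat with the new model belonging to that term. We obtain $M_i\subset X_i$, pseudometrics and metrics $d_i\le\rho_i$, and maps
$$M_0=X_0\xleftarrow{\ p_0\ }X_1\xleftarrow{\ p_1\ }X_2\longleftarrow\cdots$$
with $d_{i+1}\ge p_i^*\rho_i$. By the uniformity in (2), we can make the selections so that the following hold.

- There are maps $s_i:X_i\to X_{i+1}$ and homotopies $h_i:1\simeq p_is_i$ and $g_i:1\simeq s_ip_i$. The tracks of $h_i$ and $p_ig_i$ have $d_i$-diameter at most $2^{-i}$.
- The cells of $X_i$, the chain maps and homotopies of Lemma 3, and the algebraic cobordism to $\sigma(M_i)$ have $d_i$-size at most $2^{-i}$.

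Let $X=\varprojlim X_i$, with projections $\pi_i$. It is a compact metrizable space of dimension at most $n$.

*$X$ is an ANR homotopy equivalent to $M_0$.* Write $p_{m,t}:X_t\to X_m$ and $s_{t,i}:X_i\to X_t$ for the composites. If $m<t$, then $p_{m,t}$ does not increase distances from $d_t$ to $\rho_m$. So $p_{m,t}s_{t,i}$ and $p_{m,t+1}s_{t+1,i}$ are $2^{-t}$-close in $\rho_m$. Letting $t\to\infty$ gives maps $r_i:X_i\to X$ with
$$r_i=r_{i+1}s_i,\qquad \rho_m(\pi_mr_i,\,p_{m,i})\le2^{1-i}\quad(m<i).\tag{$\dagger$}$$

The homotopy $r_{i+1}g_i\pi_{i+1}$ joins $r_{i+1}\pi_{i+1}$ to $r_i\pi_i$. By $(\dagger)$, its tracks have $\rho_m$-diameter at most $3\cdot2^{-i}$ for $m<i$. Also $r_t\pi_t\to1$ uniformly. Concatenating gives homotopies $r_i\pi_i\simeq1_X$ whose size tends to $0$ as $i\to\infty$.

Thus $X$ is $\varepsilon$-dominated by ANRs for every $\varepsilon>0$. By Hanner's theorem [H], such a space is an ANR.

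Similarly, the homotopies $p_{i,t}h_ts_{t,i}$, for $t\ge i$, concatenate to a homotopy $1\simeq\pi_ir_i$ of $d_i$-size at most $2^{1-i}$. By $(\dagger)$, the maps $r_i$ carry small sets to small sets. They therefore form a small homotopy equivalence over $X$. In particular, $X\simeq M_0$.

*$X$ is a homology manifold.* The $r_i$ carry the fundamental classes to a single class $[X]$. By Lemma 3, cap product with $[X]$, computed on $C(X_i)$, has a chain inverse and chain homotopies whose sizes in $X$ tend to $0$.

Fix $x\in X$, and let $U_t$ be the open $t$-ball about $x$. For $u<t$, cap product gives a map
$$H^{n-*}(U_t)\to H_*(X,X-U_u).$$
If $i$ is large enough in terms of $t-u$, the chain inverse gives a map
$$H_*(X,X-U_t)\to H^{n-*}(U_u).$$
The chain homotopies show that the composites, in either order, are the restriction maps to smaller balls. Passing to the direct limit and using the local contractibility of $X$, we get
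$$H_*(X,X-\{x\})\cong\varinjlim H^{n-*}(U_t)\cong H^{n-*}(\mathrm{point}).$$

*The index.* We recall the chain-level description of Quinn's invariant [Q2; R3, §25]. Choose a degree one map $X\to S^n$. An $n$-dimensional symmetric Poincaré complex $C$ over $X$ of sufficiently small size can be made transverse to a point of $S^n$ [Y]. The inverse image is a $0$-dimensional complex, whose signature we denote by $\tau(C)$. Then
$$I(X)=\tau(C(X)).$$

The number $\tau$ is additive and invariant under sufficiently small cobordisms. It vanishes on a complex placed at a single point, and $\tau(E\otimes C)=\operatorname{sign}(E)\,\tau(C)$. For a closed oriented manifold mapping to $X$, it is the degree of the map.

Apply $\tau$ to Lemma 3 for $X_i$, with $i$ large. The map $M_i\to X$ has degree one, $C(X_i)$ represents $C(X)$, and $K$ is cobordant to the symmetrization of $E\otimes C(M_i)\oplus\theta$. Hence
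$$1=I(X)\pm\operatorname{sign}(E),$$
where the sign is fixed by the orientation conventions in dimension $n$. Sums of copies of $\pm E_8$ have every signature divisible by $8$, so we may choose $E$ to make $I(X)=\iota$. ∎
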